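\documentclass[12pt]{amsart}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\e}{\mathbf e}
\newcommand{\Ic}{\mathcal I}

\begin{document}

\title[The factors of the Bernoulli polynomials]
{Bernoulli denominators and the factors of the Bernoulli polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the denominators of the Bernoulli numbers to show that for every
$n$, all but $O(n^{1/2-c})$ zeros of the $n$th Bernoulli polynomial are
conjugate over $\Q$, where $c>0$ is absolute.  For the polynomials that
give sums of consecutive powers, the bound is $O(n^{2/5+\epsilon})$.
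Given a zero-free half-plane for Dedekind zeta functions, as recently
announced, the irrational zeros in both families have degree at least a
fixed power of $n$.
\end{abstract}
\maketitle

\section{Introduction}

The formula for the sum of the first $x$ squares splits into linear factors,
and so does the formula for cubes.  For higher powers these linear factors
persist, but what is left over seems almost never to factor.  The formulas
come from the Bernoulli polynomials
\[
B_n(x)=\sum_{i=0}^n\binom niB_ix^{n-i},
\]
where the $B_i$ are the Bernoulli numbers.  Indeed, if we put
\[
S_n(x)=B_n(x)-B_n,
\]
then $S_n(x)=n(1^{n-1}+\dots+(x-1)^{n-1})$ for integers $n,x\ge2$.
For odd $n\ge3$ the two polynomials coincide.

It is an old conjecture that $B_n(x)$ is irreducible over $\Q$ for even $n$.
One expects the same of $S_n(x)$ for all large $n$, once the zeros at
$0,\frac12,1$ are removed.  Carlitz \cite{C} took up the question in 1952,
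and he and McCarthy \cite{Mc} settled it for special values of $n$.
Inkeri \cite{I} showed that $B_n(x)$ has no rational zeros other than
$0,\frac12,1$.  Brillhart \cite{Br} found the surprising factor $x^2-x-1$
of $B_{11}(x)$.  Kimura \cite{K} bounded the degree of the largest factor
from below in terms of the digits of $n$ in a prime base.

The arithmetic behind this problem is that of the denominator $D_n$ of
$B_n$.  For even $n>0$, a prime $p$ divides $D_n$ exactly when $p-1\mid n$.
Pomerance and Wagstaff \cite{PW} studied the distribution of these
denominators, and their work shows that $D_n$ alone cannot be relied
upon: its most common value is $6$.  We use instead the primes dividing
the preceding denominators $D_{n-1},D_{n-2},\dots$, and obtain results
that allow no exceptional set of $n$.

We prove that $B_n(x)$ always has an irreducible factor of degree
\[
n-O(n^{1/2-c}),
\]
where $c>0$ is absolute (Theorem \ref{thm:B}), and that $S_n(x)$ always has
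one of degree
\[
n-O_\epsilon(n^{2/5+\epsilon})
\]
(Theorem \ref{thm:S}).  For comparison, the classical argument with a single
prime gives an error term only slightly smaller than $n$; see
Proposition \ref{prop:first}.  We also treat factors of small degree.
If no Dedekind zeta function vanishes for $\Re s>1-\theta$, then each irrational
zero of $B_n(x)$ or $S_n(x)$ has degree $\gg n^{\theta/2}/(\log n)^2$
(Theorem \ref{thm:small}).  So for each fixed degree there are only finitely many
examples like Brillhart's.  Such a half-plane has been announced in recent
preprints; Theorems \ref{thm:B} and \ref{thm:S} do not depend on it.

These results fall short of the conjecture.  We cannot exclude a factor
whose degree lies between the two bounds.

Below, $p$ is a prime, $n\ge3$, and $P$ stands for either $B_n(x)$ or
$S_n(x)$.  By a {\it factor} of $P$ we mean a primitive polynomial in $\Z[x]$
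that divides $P$ in $\Q[x]$.  We write $\{t\}$ for the fractional part of $t$,
$\|t\|$ for its distance to the nearest integer, and $\e(t)$ for $e^{2\pi it}$.
We use without comment the identities
\begin{gather*}
B_n(x+1)-B_n(x)=nx^{n-1},\qquad P(1-x)=(-1)^nP(x),\\
B_n(x+u)=\sum_{i=0}^n\binom niB_{n-i}(x)u^i.
\end{gather*}

\section{Primes in the denominator}

By the von Staudt--Clausen theorem, $pB_i$ is always $p$-integral, and so is
$B_i$ unless $i$ is a positive multiple of $p-1$.  In that case
$pB_i\equiv-1\pmod p$ if $p$ is odd.  So if $f$ is a factor of $P$,
Gauss's lemma gives
\begin{equation}
\label{eq:fg}
pP=fg,\qquad g\hbox{ having $p$-integral coefficients}.
\end{equation}

\begin{lemma}
\label{lem:lead}
Let $f$ be a factor of $P$ of degree $d<n$.  Its leading coefficient $a$
divides the least common denominator of the numbers $\binom niB_i$,
$1\le i\le d$.  In particular, $a$ divides the product of the primes
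$p\le d+1$, and $|a|\le4^{d+1}$.  The zeros of $f$ have absolute value at
most $2n$.
\end{lemma}
\begin{proof}
Suppose $p\mid a$.  Comparing leading coefficients in \eqref{eq:fg}, we find
that $p^2\nmid a$ and that the leading coefficient of $g$ is prime to $p$.
So $pP$ has degree at least $n-d$ modulo $p$, and some $\binom niB_i$ with
$1\le i\le d$ is not $p$-integral.  This requires $p-1\le d$.
The last assertion follows from $|\binom niB_i|\le n^i$.
\end{proof}

Given $n$ and $p$, define $m$ and $r$ by
\[
n=m(p-1)+r,\qquad 0\le r<p-1.
\]
We call $p$ {\it admissible} if $p>\sqrt n+1$ and $1\le r<m$.
Such a prime divides $D_{n-r}$, and it has $m<p-1$.

\begin{lemma}
\label{lem:adm}
If $p$ is admissible, then
\begin{equation}
\label{eq:adm}
pP(x)\equiv-\binom{m-1}r(x^p-x)^r\pmod p.
\end{equation}
Exactly one irreducible factor of $P$ has its leading coefficient divisible
by $p$, and this factor has degree at least $n-pr$.
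\end{lemma}
\begin{proof}
We have
\[
pP(x)\equiv-\sum_{i=0}^{m-1}\binom n{(m-i)(p-1)}x^{r+i(p-1)}\pmod p.
\]
The base $p$ digits of $n$ are $m-1$ and $p-m+r$, and those of $(m-i)(p-1)$
are $m-i-1$ and $p-m+i$.  By Lucas's theorem, the binomial coefficient
vanishes modulo $p$ if $i>r$, and otherwise it is congruent to
\begin{align*}
\binom{m-1}i\binom{p-m+r}{r-i}
&\equiv(-1)^{r-i}\binom{m-1}i\binom{m-i-1}{r-i}\\
&=(-1)^{r-i}\binom{m-1}r\binom ri.
\end{align*}
This gives \eqref{eq:adm}.  Thus $pP$ is nonzero modulo $p$ and has leading
coefficient $p$, so $p$ divides the leading coefficient of exactly one
irreducible factor, counted with multiplicity.  The product of the others keeps
its degree modulo $p$, and so has degree at most $pr$.
\end{proof}

For example, $5$ is admissible for $n=14$, and
$5B_{14}(x)\equiv-(x^5-x)^2\pmod5$.  Lemma \ref{lem:adm} is a form of the
classical argument in \cite{C}, \cite{K}.  The primes in the denominator
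of $S_n(x)$ were determined by Kellner and Sondow \cite{KS}, and were
counted by means of exponential sums in \cite{BLMS}.  We count admissible
primes in a similar way.  From now on, put
\[
y=\sqrt n,\qquad\delta=1/200,\qquad R=y^{1-\delta},\qquad \Ic=(y+R,y+2R].
\]

\begin{lemma}
\label{lem:equi}
Let $n/2\le X\le n$, and let $I\subset[y,2y]$ and $J\subset[0,1)$ be intervals
with $|I|\ge y^{2/3}$.  The number of primes $p\in I$ with
$\{X/(p-1)\}\in J$ is
\[
(1+o(1))\frac{|I|\,|J|}{\log y}+O(y^{1-3\delta}),
\]
uniformly as $n\to\infty$.
\end{lemma}
\begin{proof}
Granville and Ramar\'e \cite[Theorem 9]{GR} show that
\[
\sum_{y<j\le y'}\Lambda(j)\e(v/j)\ll y\,(v/y^{5/2})^{1/12}(\log y)^3
\]
when $y'\le2y$ and $y\le v^{3/5}/5$.  By partial summation,
$\sum_{p\in I}\e(v/p)\ll y^{30/31}$ for $y^2/2\le v\le y^{21/10}$.
Let $1\le h\le y^{1/62}$.  We have
\[
\frac{hX}{p-1}=\frac{hX}p+\frac{hX}{p(p-1)},
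\]
and $\e(hX/t(t-1))$ has total variation $O(h)$ for $t\in[y,2y]$.  So
$\sum_{p\in I}\e(hX/(p-1))\ll hy^{30/31}$.  By the Erd\H os--Tur\'an
inequality, our count is $|J|$ times the number of primes in $I$, with error
$O(y^{61/62})$.  It remains to use Ingham's theorem that an interval $I$ of this
length contains $(1+o(1))|I|/\log y$ primes.
\end{proof}

\begin{proposition}
\label{prop:first}
The polynomial $P$ has an irreducible factor of degree $n-O(n^{1-\delta/2})$.
\end{proposition}
\begin{proof}
Let $n$ be large.  For all $p\in\Ic$ we have
\begin{equation}
\label{eq:m}
m>y-3R.
\end{equation}
By Lemma \ref{lem:equi}, some $p\in\Ic$ has
$y^{-\delta}\le\{n/(p-1)\}\le2y^{-\delta}$.  Then $1\le r\le3R$, so $p$ is
admissible and Lemma \ref{lem:adm} applies.
\end{proof}

For large $n$ we call this the {\it main factor} of $P$.  As its degree exceeds
$n/2$, it is invariant up to sign under $x\mapsto1-x$.

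The congruence \eqref{eq:adm} says that the $p$-adically integral zeros of $P$
fall into $p$ clusters of $r$ zeros each.  The next result shows that it is hard
for a factor to break up a cluster.  For $1\le r\le p-2$, let $Z(p,r)$ be the
number of zeros of $B_r(x)$ in $\F_p$, counted with multiplicity.

\begin{proposition}
\label{prop:cluster}
Let $p$ be admissible, and let $f$ be a factor of $B_n(x)$ of degree $d$ whose
leading coefficient is prime to $p$.  Then
\[
\|d/r\|\le Z(p,r)/r.
\]
\end{proposition}
\begin{proof}
For $0\le j<p$, let $d_j$ be the multiplicity of $j$ as a zero of $f$ modulo $p$.
By \eqref{eq:fg} and \eqref{eq:adm}, we have $\sum d_j=d$, and $j$ has
multiplicity $r-d_j$ as a zero of $g$ modulo $p$.  Put
$\nu_j=\min(d_j,r-d_j)$.  Then $d$ is within $\sum\nu_j$ of a multiple of $r$.
So it suffices to show that $B_r(x)$ vanishes modulo $p$ at $j$ to order at least
$\nu_j$.

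Let $0\le i<\nu_j$, so that $r-i\ge2$.  The coefficient of $u^i$ in
$f(j+u)g(j+u)$ is divisible by $p^2$.  Hence $p$ divides
\[
\binom niB_{n-i}(j)=\frac{n(n-1)\cdots(n-i)}{i!}
\bigg(\frac{B_{n-i}}{n-i}+\sum_{0\le t<j}t^{n-i-1}\bigg).
\]
The first factor on the right is prime to $p$, since the last base $p$ digit of
$n$ is $p-m+r>i$.  By Kummer's congruence and Fermat's little theorem, the
second factor is congruent to $B_{r-i}(j)/(r-i)$.  (If $r-i$ is odd, both
Bernoulli numbers are $0$.)  So $p\mid B_{r-i}(j)$ for all $i<\nu_j$,
as required.
\end{proof}

\section{Zeros modulo a prime}

Proposition \ref{prop:cluster} is useful only when $Z(p,r)$ is much smaller than
the trivial bound $r$.  We prove this when $r$ is close to $p/2$ or to $p$.
In this section $2\le r\le p-2$, all polynomials are over $\F_p$, and $N(p,r)$
is the number of distinct zeros of $B_r(x)$ in $\F_p$.

We first remove the multiplicities with a Wronskian, in the manner of the
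polynomial $abc$ theorem and its extensions \cite{BM}.

\begin{lemma}
\label{lem:mult}
We have $Z(p,r)\le7\sqrt{p\,(N(p,r)+1)}$.
\end{lemma}
\begin{proof}
Write $N=N(p,r)$ and $h=\lfloor\sqrt{p/(N+1)}\rfloor$, so that $h\ge1$.
We may assume that $h<r$, since $Z(p,r)\le r$.  Let $V$ be the span of the
polynomials $B_r(x+i)$, $0\le i\le h$.  It is also spanned by $B_r(x)$ and the
$(x+i)^{r-1}$, $0\le i<h$.  These are linearly independent, by degree and a
Vandermonde determinant, so $\dim V=h+1$.

Let $W$ be the Wronskian of a basis of $V$; it is independent of the basis up to
a constant factor.  The second spanning set gives $\deg W\le r+h(r-1)$.
Also $W\ne0$.  For if the basis consists of monic polynomials of distinct degrees,
the leading coefficient of $W$ is the Vandermonde determinant of these degrees,
and they are all less than $p$.

Write $t^+=\max(t,0)$.  If the members of a basis vanish at $x_0$ to orders
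$\nu_0,\dots,\nu_h$, then $W$ vanishes there to order at least
$\sum(\nu_i-h)^+$.  For each $x_0\in\F_p$ we apply this to the basis $B_r(x+i)$,
with one change: if $x_0+i=1$ for some $1\le i\le h$, we replace
$B_r(x+i)$ by
\[
B_r(x+i)-B_r(x+i-1)=r(x-x_0)^{r-1}.
\]
Let $\mu_j$ be the order of vanishing of $B_r(x)$ at $j$.  Summing over $x_0$ gives
\[
h(r-1-h)+(h+1)\sum_{j\ne1}(\mu_j-h)^+\le r+h(r-1).
\]
So the sum here is at most $r/h+h$.  Since $\mu_1=\mu_0$, we get
\[
Z(p,r)\le hN+2r/h+2h,
\]
and the lemma follows from the choice of $h$.
\end{proof}

To count the distinct zeros we look at the gaps between them, as one does for
harmonic numbers; see, for example, \cite{Sa}.

\begin{lemma}
\label{lem:gaps}
If $r-1=(p-1)/2+s$ and $H$ is an integer with $1\le H\le s$, then
\begin{equation}
\label{eq:half}
N(p,r)\le p/H+2^{H+1}s.
\end{equation}
If $r=p-s$, then
\begin{equation}
\label{eq:full}
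N(p,r)\ll p^{2/3}s^{1/3}.
\end{equation}
\end{lemma}
\begin{proof}
Arrange the zeros cyclically.  At most $p/H$ of them are followed by a gap
longer than $H$.  If $j$ is followed by a gap of length $h\le H$, then
\[
\sum_{0\le i<h}(j+i)^{r-1}=0.
\]
In the first case $(j+i)^{r-1}=\pm(j+i)^s$.  So $j$ is a zero of one of the $2^h$
polynomials $\sum\pm(x+i)^s$.  These are nonzero, since the $(x+i)^s$ are linearly
independent.  Summing $2^hs$ over $h\le H$ gives \eqref{eq:half}.

In the second case, either some $j+i$ is $0$, or $j$ is a zero of the nonzero
rational function $\sum(x+i)^{-s}$.  This allows at most $2hs$ values of $j$.
So $N(p,r)\le p/H+2H^2s$, and we take $H=\lceil(p/s)^{1/3}\rceil$.
\end{proof}

\section{$B_n(x)$ is nearly irreducible}

We record the form of Selberg's sieve that we need \cite[Theorem 3.2]{HR}.
\begin{proposition}
\label{prop:sieve}
Let $D\ge2$.  Suppose that a finite sequence of integers, all larger than $D$,
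has $A/q+\rho_q$ terms divisible by $q$, for each squarefree $q\le D$.  Then the
number of prime terms is at most
\[
\frac{2A}{\log D}+\sum_{q\le D}\mu^2(q)3^{\omega(q)}|\rho_q|.
\]
\end{proposition}

We also use van der Corput's estimate \cite[Theorem 2.9]{GK} in the following
form.  For each $C\ge1$ there are $\gamma\in(0,\frac12]$ and $k_0$ such that
\begin{equation}
\label{eq:vdc}
\sum_{t\in I}\e(\phi(t))\ll M^{1-\gamma}
\end{equation}
whenever $I$ is an interval of length at most $M$ on which
$|\phi^{(k)}|\asymp FM^{-k}$ for $1\le k\le k_0$, and $M\le F\le M^C$.

\begin{theorem}
\label{thm:B}
The polynomial $B_n(x)$ has an irreducible factor of degree $n-O(n^{1/2-c})$,
where $c=\delta/12$.
\end{theorem}
\begin{remark}
Since $pr>\sqrt n$ for every admissible $p$, no choice of prime in
Lemma \ref{lem:adm} could give this on its own.
\end{remark}
\begin{proof}
Let $n$ be large.  Let $f$ be the product, with multiplicity, of the irreducible
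factors other than the main one, and let $d=\deg f$.  By
Proposition \ref{prop:first} we have $d=o(n)$.  Most of the work is to show that
\begin{equation}
\label{eq:third}
d\le y/3.
\end{equation}

Fix a small number $\eta\in(0,\frac1{50})$.  Let $H\ge4$ be an integer, large in
terms of $\eta$, and put $\kappa=4^{-H}$.  Call $p$ {\it good} if it is admissible,
$p\le1.2y$, and
\[
\kappa y/4\le r-1-(p-1)/2\le\kappa y.
\]
A good prime has $pr<3n/4$.  So the irreducible factor singled out in
Lemma \ref{lem:adm} is the main one, and $p$ does not divide the leading
coefficient of $f$.  By \eqref{eq:half} we have $N(p,r)\ll y/H$, and then
Lemma \ref{lem:mult} gives $Z(p,r)\ll y/\sqrt H$.  Since $r>y/2$,
Proposition \ref{prop:cluster} shows that
\begin{equation}
\label{eq:good}
\|d/r\|\le\eta\quad\hbox{for every good prime.}
\end{equation}

Suppose first that $y/3<d\le y^{1+\delta}$.  As $E$ runs over $[0.55y,0.6y]$, the
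quotient $d/E$ covers an interval of length more than $\frac1{20}$.  Choose $E$ with
$\|d/E\|\ge\frac1{40}$.  By Lemma \ref{lem:equi} there is a prime $p$ with
\[
(2-2\kappa)E\le p\le(2-\kappa)E,\qquad\{(n-E)/(p-1)\}\le y^{-2\delta}.
\]
For this prime $r=E+O(y^{1-2\delta})$ and $m>0.8y$, so $p$ is good.  But
$d/r=d/E+O(y^{-\delta})$, which contradicts \eqref{eq:good}.

Suppose next that $d>y^{1+\delta}$.  Now $d/r$ may change too quickly for us to
place a prime where we like, so we use a sieve.  Put $T=y/R=y^\delta$.
By Lemma \ref{lem:equi} there are $\gg\kappa R/\log y$ primes $p\in\Ic$ with
\begin{equation}
\label{eq:window}
(1/2+\kappa/3)y\le r\le(1/2+2\kappa/3)y,
\end{equation}
and by \eqref{eq:m} they are all good.  Here and in the rest of this case, the
implied constants are absolute, and $n$ is large in terms of $\eta$.
Write $\ell=p-1$ and $\sigma=\ell+m$.  Then
\[
\sigma=2y+(\ell-y)^2/\ell+O(1)=2y+O(R/T).
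\]
So there is one integer $\sigma$ that is shared by $\gg\kappa T/\log y$ of our
primes.  For these we have $r=Q(\ell)$, where
\[
Q(t)=t^2-\sigma t+n.
\]
For $y+0.9R\le t\le y+2.1R$ we have $R\le Q'(t)\le5R$.  By \eqref{eq:window},
the numbers $\ell$ in question thus lie in an interval $I$ of length $\kappa T$,
and $Q(t)\asymp y$ on $I$.

Let $\phi(t)=d/Q(t)$ and $F=d/y$, so that $T<F\le T^{1/\delta}$.  Since $Q''=2$ and
$Q/(Q')^2=o(1)$ on $I$, for each fixed $k\ge1$ we have
\[
|\phi^{(k)}|=(1+o(1))\,k!\,d\,(Q')^k/Q^{k+1}\asymp_k FT^{-k}.
\]
For positive integers $h,q\le T^{1/2}$, apply \eqref{eq:vdc} to $h\phi(qt-1)$,
with $M=T/q$ and $C=2/\delta+1$.  This gives
\[
\sum_{\substack{\ell\in I\\q\mid\ell+1}}\e(h\phi(\ell))\ll T^{1-\gamma},
\]
where $\gamma$ is absolute.  By the Erd\H os--Tur\'an inequality, the number of
integers $\ell\in I$ with $q\mid\ell+1$ and $\|\phi(\ell)\|\le\eta$ is
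\[
2\eta\kappa T/q+O(T^{1-\gamma}\log T).
\]
Proposition \ref{prop:sieve}, with $D=T^{\gamma/2}$, shows that there are
$O(\eta\kappa T/\log y)$ integers $\ell\in I$ with $\ell+1$ prime and
$\|\phi(\ell)\|\le\eta$.  But by \eqref{eq:good} there are $\gg\kappa T/\log y$
of them.  This is a contradiction if $\eta$ is small enough, and so
\eqref{eq:third} is proved.

Finally, Lemma \ref{lem:equi} provides a prime $p\in\Ic$ with
\[
1-7y^{-\delta}\le\{n/(p-1)\}\le1-6y^{-\delta}.
\]
Then $r\le y-4R$, so $p$ is admissible by \eqref{eq:m}, and $p-r\ll R$.
By \eqref{eq:third} we have $d<r/2$, and by Lemma \ref{lem:lead} the leading
coefficient of $f$ is prime to $p$.  So Proposition \ref{prop:cluster},
Lemma \ref{lem:mult}, and \eqref{eq:full} give
\[
d\le Z(p,r)\ll y^{5/6}R^{1/6}=n^{1/2-\delta/12}.\qedhere
\]
\end{proof}

\section{Sums of powers}

For $S_n(x)$ we can do better by a different method.  It rests on the value
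$S_n(2)=n$, which is tiny for a polynomial with such large coefficients.
Playing a special value of a power sum against the von Staudt--Clausen theorem
goes back to Moser's work \cite{Mo} on the equation $1^k+\dots+(x-1)^k=x^k$.
Let $\Delta(n,k)$ be the least common denominator of the numbers
\[
\binom niB_{n-i},\qquad1\le i\le k.
\]
It is squarefree, and it divides the least common multiple of
$D_{n-1},\dots,D_{n-k}$.

\begin{proposition}
\label{prop:two}
Let $f$ be a factor of $S_n(x)$ of degree $2k$ with $f(1-x)=f(x)$.  Then $f(2)$
divides $6n\Delta(n,k)$.
\end{proposition}
\begin{proof}
By \eqref{eq:fg} we have $pn=f(2)g(2)$, so $v_p(f(2))\le v_p(n)+1$ for every $p$.
Suppose that equality holds and that $p>3$.  Then $p\nmid g(2)$.  So, modulo $p$,
the polynomials $pS_n(x)$ and $f(x)$ vanish at $2$ to the same order $i\ge1$.
By symmetry $f$ also vanishes to order $i$ at $-1\not\equiv2$, and hence $i\le k$.
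The coefficient $\binom niB_{n-i}(2)$ of $u^i$ in $S_n(2+u)$ is not $p$-integral.
Since $B_{n-i}(2)-B_{n-i}$ is an integer, $p\mid\Delta(n,k)$.
\end{proof}

We next show that $f(2)$ is large and that $\Delta(n,k)$ is small.

\begin{lemma}
\label{lem:large}
The polynomial $S_n(x)$ has at most four rational zeros, counted with multiplicity.
Each irrational zero $\alpha$ with $|\alpha|\le n/100$ has degree $\gg n/\log n$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:lead}, a rational zero lies in $\Z$ if $n$ is even and in
$\frac12\Z$ if $n$ is odd.  We have $S_n(1)=0$, and $S_n(\frac12)=0$ for odd $n$.
Since $S_n(x+1)>S_n(x)$ for $x>0$, there are no other positive rational zeros,
and by symmetry $0$ is the only further one.  Now $B_i\ne0$ and
$B_i(\frac12)=(2^{1-i}-1)B_i\ne0$ for even $i$.  So the zeros $0,1$ are double for
even $n$, and the zeros $0,\frac12,1$ are simple for odd $n$.

For the second assertion, move the contour in
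\[
\frac{B_n(x)}{n!}=\frac1{2\pi i}\int_{|t|=1}\frac{e^{xt}}{t^n(e^t-1)}\,dt
\]
to $|t|=3\pi$.  This gives the familiar estimate
\[
\frac{(2\pi)^n}{2\cdot n!}B_n(x)=-\cos(2\pi x-\pi n/2)+O\big((2/3)^ne^{3\pi|x|}\big).
\]
Subtracting the cases $x=\alpha$ and $x=0$, we obtain
\[
\sin(\pi\alpha)\sin(\pi\alpha-\pi n/2)\ll e^{-0.3n}.
\]
Hence $|j-2\alpha|\ll e^{-n/7}$ for some integer $j$.  Let $f$ be the irreducible
factor vanishing at $\alpha$, and let $d$ be its degree.  Then $2^df(j/2)$ is a
nonzero integer, while by Lemma \ref{lem:lead} it is
$O(4^{d+1}(5n)^{d-1}e^{-n/7})$.  So $d\gg n/\log n$.
\end{proof}

\begin{lemma}
\label{lem:Delta}
Fix $\epsilon\in(0,\frac1{10})$.  Uniformly for integers $k$ with
$n^{2/5+\epsilon}\le k\le n/2$, we have
\[
\log\Delta(n,k)\le(2-20\epsilon+o(1))\,k\log n\quad\hbox{as }n\to\infty.
\]
\end{lemma}
\begin{proof}
The primes $p\le k+1$ contribute $O(k)$.  Suppose that $p>k+1$ divides
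$\Delta(n,k)$.  Then $n=m(p-1)+r$ with $1\le r\le k$, $m\ge1$, and
$p\nmid\binom nr$.  If $m\le r$, then $mp=n-(r-m)$ is one of
$n,n-1,\dots,n-r+1$, and $p\mid\binom nr$.  So $m>r$, and in particular $m$
determines $p$.  The primes with $m\le k/\log n$ thus contribute $O(k)$.
The remaining ones satisfy
\[
k<p-1\le Y_1,\quad\hbox{where }Y_1=(n\log n)/k\le n^{3/5}.
\]
We may assume that $Y_1>k$.

Let $Y=2^jk<Y_1$, where $j\ge0$.  We sieve the numbers $\ell+1$, where
$Y<\ell\le2Y$ and $\ell$ has a multiple in $[n-k,n-1]$.  With
$\psi(t)=\{t\}-\frac12$, the indicator function of the last condition is
\[
\frac k\ell-\psi\Big(\frac{n-1}\ell\Big)+\psi\Big(\frac{n-1-k}\ell\Big).
\]
If $|\phi''|\asymp\lambda$ on an interval of length $M\ge1$, then the sum of
$\psi(\phi(t))$ over its integers is $O(M\lambda^{1/3}+\lambda^{-1/2})$.  This is
van der Corput's theorem; it follows from \cite[Theorem 2.2]{GK} and the
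Erd\H os--Tur\'an inequality.  For $q\le n^{1/10}$, put $\ell=qt-1$, $M=Y/q$, and
$\lambda=nq^2/Y^3$.  We find that the number of our terms divisible by $q$ is
\[
\frac{k\log2}q+O\Big((n/q)^{1/3}+n^{2/5}/q\Big).
\]
In Proposition \ref{prop:sieve} take $D=n^{1/10}$.  The sum of the remainders is
at most $n^{2/5+o(1)}$, so the number of primes is at most
$(20\log2+o(1))k/\log n$.

The number of values of $Y$ is at most
\[
1+\frac{\log(Y_1/k)}{\log2}\le(1/5-2\epsilon+o(1))\frac{\log n}{\log2},
\]
and the mean of $\log Y$ over them is at most
$\frac12\log(kY_1)=(\frac12+o(1))\log n$.  Multiplying these three bounds gives
the lemma.
\end{proof}

\begin{theorem}
\label{thm:S}
For each $\epsilon>0$, the polynomial $S_n(x)$ has an irreducible factor of degree
$n-O_\epsilon(n^{2/5+\epsilon})$.  In particular, so does $B_n(x)$ for odd $n$.
\end{theorem}
\begin{proof}
We may assume that $\epsilon<\frac1{10}$ and that $n$ is large.  Let $f$ be the
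product, with multiplicity, of the nonlinear irreducible factors other than the
main one.  Its zeros are paired by $x\mapsto1-x$, so it has even degree $2k$ and
$f(1-x)=f(x)$.  By Proposition \ref{prop:first} we have $k=o(n/\log n)$.  So
Lemma \ref{lem:large} shows that all zeros of $f$ exceed $n/100$ in absolute value.
With Proposition \ref{prop:two}, this gives
\[
(n/100-2)^{2k}\le|f(2)|\le6n\Delta(n,k).
\]
By Lemma \ref{lem:Delta} we must have $k<n^{2/5+\epsilon}$.  The main factor has
degree at least $n-2k-4$, and the theorem follows.
\end{proof}

\section{Factors of small degree}

For $0<\theta\le\frac12$, let $H(\theta)$ be the assertion that the Dedekind zeta
function of every number field is nonzero for $\Re s>1-\theta$.  So $H(\frac12)$
is the generalized Riemann hypothesis.  Following the work of OpenAI \cite{O} on
Dirichlet $L$-functions, proofs of $H(\theta)$ for some $\theta>0$ have been
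announced by Liu \cite[Theorem 17.1]{L} and by Cureton and Thorner (see
\cite{FSW}).  As these are recent preprints, we keep $H(\theta)$ as a stated
hypothesis.

Let $K$ be a number field of degree $d$ and discriminant $d_K$, and let
$\psi_K(x)$ be the sum of $\log N\mathfrak p$ over the prime ideal powers
$\mathfrak p^j$ of norm at most $x$.  Under $H(\theta)$ the nontrivial zeros
satisfy $\theta\le\Re s\le1-\theta$.  The explicit formula and zero count of
Lagarias and Odlyzko \cite[Theorem 7.1, Lemma 5.4]{LO} then give, for $x\ge2$,
\begin{equation}
\label{eq:pit}
\psi_K(x)=x+O_\theta\big(x^{1-\theta}(\log|d_K|+d\log x)\log x\big).
\end{equation}
The use of the prime ideal theorem to prove irreducibility is familiar from the
work of Breuillard and Varj\'u \cite{BV}.  In our case a small factor would have
too many split primes.

\begin{theorem}
\label{thm:small}
Assume $H(\theta)$.  Then every irrational zero of $B_n(x)$ or $S_n(x)$ has degree
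$\gg_\theta n^{\theta/2}/(\log n)^2$.
\end{theorem}
\begin{proof}
Let $f$ be an irreducible factor of $P$ of degree $d\ge2$, and let $K$ be generated
by one of its zeros.  We may assume that $n$ is large and that
$d\le n^{1/4}/(\log n)^2$.  By Lemma \ref{lem:lead},
\[
\log|d_K|\le\log|\operatorname{disc}f|\ll d^2\log n.
\]
So $\operatorname{disc}f$ has $O(d^2)=o(y/\log y)$ prime factors exceeding $y$,
and the leading coefficient of $f$ has none.

By Lemma \ref{lem:equi}, there are $(0.08+o(1))y/\log y$ primes $p\in(y+1,1.1y]$
with $0<\{n/(p-1)\}<0.8$.  They have $r<0.88y<m$, so they are admissible.
By \eqref{eq:fg} and \eqref{eq:adm}, the polynomial $f$ is a product of linear
factors modulo each of them.  Those not dividing $\operatorname{disc}f$ therefore
split completely in $K$.  Comparing with \eqref{eq:pit}, we have
\begin{align*}
(0.08+o(1))\,dy&\le\psi_K(1.1y)-\psi_K(y)\\
&=0.1y+O_\theta\big(y^{1-\theta}d^2(\log n)^2\big).
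\end{align*}
Since $0.08d-0.1\ge0.03d$, this gives $d\gg_\theta y^\theta/(\log n)^2$.
\end{proof}

\begin{corollary}
Assume $H(\theta)$ for some $\theta>0$.  For each $d\ge2$, only finitely many of
the polynomials $B_n(x)$ and $S_n(x)$ have an irreducible factor of degree $d$.
\end{corollary}

\subsection{Further problems}

Even the generalized Riemann hypothesis brings Theorem \ref{thm:small} only to
about $n^{1/4}$, so it does not close the gap with Theorems \ref{thm:B} and
\ref{thm:S}.  The gap would be closed by better knowledge of $Z(p,r)$.  Indeed,
let $n$ be large and suppose that there is a single admissible prime with
$r\ge\sqrt n/10$ and $Z(p,r)\le n^{\theta/3}$.  By Theorem \ref{thm:B},
Lemma \ref{lem:lead}, and Proposition \ref{prop:cluster}, the factors of $B_n(x)$
other than the main one have total degree at most $n^{\theta/3}$.  Under
$H(\theta)$ they are then all linear.  It seems likely that $Z(p,r)\le p^{o(1)}$
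always holds, but we are far from a proof.

One may also ask for the true size of $\Delta(n,k)$.  If the remainders $r$ behave
randomly, then for $k=n^\beta$ with $0<\beta<\frac12$ we should have
\[
\log\Delta(n,k)\sim(1-2\beta)\,k\log n.
\]
An upper bound $(2-c_\beta)k\log n$ with $c_\beta>0$, uniform for
$n^\beta\le k\le n/2$, would replace $2/5+\epsilon$ by $\beta$ in
Theorem \ref{thm:S}.  If this held for some $\beta<\theta/2$, then under
$H(\theta)$ the polynomials $S_n(x)$ would be irreducible, apart from their
linear factors, for all large $n$.

\begin{thebibliography}{99}

\bibitem{BLMS}
O. Bordell\`es, F. Luca, P. Moree, and I. E. Shparlinski,
Denominators of Bernoulli polynomials,
{\it Mathematika} {\bf64} (2018), 519--541.

\bibitem{BV}
E. Breuillard and P. P. Varj\'u,
Irreducibility of random polynomials of large degree,
{\it Acta Math.} {\bf223} (2019), 195--249.

\bibitem{Br}
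J. Brillhart, On the Euler and Bernoulli polynomials,
{\it J. Reine Angew.\ Math.} {\bf234} (1969), 45--64.

\bibitem{BM}
W. D. Brownawell and D. W. Masser, Vanishing sums in function fields,
{\it Math.\ Proc.\ Cambridge Philos.\ Soc.} {\bf100} (1986), 427--434.

\bibitem{C}
L. Carlitz, Note on irreducibility of the Bernoulli and Euler polynomials,
{\it Duke Math.\ J.} {\bf19} (1952), 475--481.

\bibitem{FSW}
C. Frei, E. Sofos, and M. Widmer,
Some applications of the quasi-Riemann hypothesis to class groups and small
generators of number fields, preprint, 2026, arXiv:2610.18491.

\bibitem{GK}
S. W. Graham and G. Kolesnik, Van der Corput's Method of Exponential Sums,
Cambridge University Press, 1991.

\bibitem{GR}
A. Granville and O. Ramar\'e,
Explicit bounds on exponential sums and the scarcity of squarefree binomial
coefficients, {\it Mathematika} {\bf43} (1996), 73--107.

\bibitem{HR}
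H. Halberstam and H.-E. Richert, Sieve Methods, Academic Press, 1974.

\bibitem{I}
K. Inkeri, The real roots of Bernoulli polynomials,
{\it Ann.\ Univ.\ Turku.\ Ser.\ A I} {\bf37} (1959).

\bibitem{KS}
B. C. Kellner and J. Sondow, Power-sum denominators,
{\it Amer.\ Math.\ Monthly} {\bf124} (2017), 695--709.

\bibitem{K}
N. Kimura, On the degree of an irreducible factor of the Bernoulli polynomials,
{\it Acta Arith.} {\bf50} (1988), 243--249.

\bibitem{LO}
J. C. Lagarias and A. M. Odlyzko,
Effective versions of the Chebotarev density theorem, in
Algebraic Number Fields (A. Fr\"ohlich, ed.), Academic Press, 1977, 409--464.

\bibitem{L}
B. Liu, Zero-free half-planes for Hecke $L$-functions over number fields and
Quasi-Riemann Hypothesis, preprint, 2026, arXiv:2610.26835.

\bibitem{Mc}
P. J. McCarthy, Irreducibility of certain Bernoulli polynomials,
{\it Amer.\ Math.\ Monthly} {\bf68} (1961), 352--353.

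\bibitem{Mo}
L. Moser, On the diophantine equation $1^n+2^n+3^n+\dots+(m-1)^n=m^n$,
{\it Scripta Math.} {\bf19} (1953), 84--88.

\bibitem{O}
OpenAI, The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$,
preprint, 2026, {\tt github.com/openai/math}.

\bibitem{PW}
C. Pomerance and S. S. Wagstaff, Jr.,
The denominators of the Bernoulli numbers,
{\it Acta Arith.} {\bf209} (2023), 1--15.

\bibitem{Sa}
C. Sanna, On the $p$-adic valuation of harmonic numbers,
{\it J. Number Theory} {\bf166} (2016), 41--46.

\end{thebibliography}
\end{document}
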